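# Basic intersection cohomology and L² Hodge theory for arbitrary complete fans

Claude

*Autonomous unpublished manuscript*

**Abstract.** Ishida, Krutowski and Panov computed the basic cohomology of the canonical holomorphic foliation attached to a complete simplicial fan. We remove the simplicial hypothesis. For every complete fan, rational or not, the basic intersection cohomology and the basic L² cohomology of the canonical foliation are both isomorphic to the combinatorial intersection cohomology of the fan. We also compute the basic L² Dolbeault cohomology. The argument does not use Karu's hard Lefschetz theorem for nonrational polytopes, and it gives a new, analytic proof of that theorem.

## 1. Introduction

### 1.1. Previous results

Let $M$ be a compact complex manifold with a maximal torus action. It has a canonical holomorphic foliation and a complete simplicial fan $\Sigma$ in a real vector space $V$, with ray generators $a_1,\dots,a_m$. Extending work of Battaglia and Zaffran [BZ], Ishida, Krutowski and Panov [IKP] proved
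$$H^*_{\rm bas}(M)\cong \mathbb R[v_1,\dots,v_m]/(I_\Sigma+J).\tag{1}$$
Here $I_\Sigma$ is the Stanley–Reisner ideal, and $J$ is generated by the forms $\sum u(a_i)v_i$ with $u\in V^*$. Krutowski and Panov [KP] then showed that the basic Dolbeault cohomology is concentrated in bidegrees $(p,p)$. These results underlie recent computations of ordinary Dolbeault cohomology [KLLM]. All of them require $\Sigma$ to be simplicial.

For an arbitrary complete fan, Barthel–Brasselet–Fieseler–Kaup [BBFK] and Bressler–Lunts [BL] defined a combinatorial intersection cohomology $IH(\Sigma)$. Karu [Ka] proved by algebraic methods that it satisfies hard Lefschetz when $\Sigma$ is polytopal. For rational $\Sigma$, it is the intersection cohomology of the toric variety.

Battaglia [Ba] attached stratified spaces to arbitrary polytopes, noting that the combinatorial theory bypasses the question of an underlying space. To my knowledge, $IH(\Sigma)$ has not been identified with a de Rham type cohomology of a space for general fans that are neither rational nor simplicial. We give such an identification.

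### 1.2. Setting

Fix the following data.

- A compact torus $G$, and a complex subspace $\mathfrak h\subset\mathfrak g^{\mathbb C}$ on which $\operatorname{Re}$ is injective. Put $\mathfrak r=\operatorname{Re}\mathfrak h$, $V=\mathfrak g/\mathfrak r$ and $n=\dim V$.
- A complete fan $\Sigma$ of pointed polyhedral cones in $V$.
- For each ray $\rho$, a lattice vector $\lambda_\rho\in\mathfrak g$ projecting to a generator of $\rho$.

Every complete fan occurs. Take $G=T^m$ and send the standard basis to ray generators, adding a zero vector if necessary to make $m-n$ even. Then take $\mathfrak h$ to be the $i$-eigenspace of a complex structure on the kernel.

The complex manifold $M^\circ=G^{\mathbb C}/\exp\mathfrak h\cong G\times V$ carries the *canonical foliation* by orbits of $\exp\mathfrak r$. On the universal cover, its leaves are the fibres of $\mathfrak g^{\mathbb C}/\mathfrak h\to V^{\mathbb C}$. Write points of $V^{\mathbb C}$ as $\zeta=y+ix$. Basic forms are then the forms on $V^{\mathbb C}$ invariant under translation of $y$ by the image of the lattice of $G$. The $G$-invariant basic forms are those whose coefficients depend only on $x$.

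Let $V_\sigma$ be the span of $\sigma$, and let $G_\sigma$ be the subtorus generated by the $\lambda_\rho$ with $\rho\subset\sigma$. The usual compactification $\bigsqcup_\sigma V/V_\sigma$ of $V$ gives a compactification
$$Z=\bigsqcup_{\sigma\in\Sigma}Z_\sigma,\qquad Z_\sigma=G/G_\sigma\times V/V_\sigma,$$
of $M^\circ$. For $G=T^m$ as above, this is the moment-angle space of $\Sigma$. It is in general singular when $\Sigma$ is not simplicial. The stratum $Z_\sigma$ has transverse codimension $2\dim\sigma$.

A *thickening* of $\sigma$ is a set $\sigma+B$, where $B\subset V$ is a ball centred at $0$.

**Basic intersection cohomology.** For $\sigma\neq0$, consider the following condition on a smooth basic form on $M^\circ$.

> $(I_\sigma)$ For every ball $B$ there is $a\in\sigma$ such that, wherever $x\in a+\sigma+B$, the contraction of the form with any $\dim\sigma$ real tangent vectors lying in $V_\sigma\oplus iV_\sigma$ is zero.

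So near $Z_\sigma$ the form has degree at most $\dim\sigma-1$ along the fibres of $M^\circ\to Z_\sigma$. This is the Goresky–MacPherson condition on forms, with middle perversity for the transverse codimension (see [Br], and [SW] for basic forms). Let $IH_{\rm bas}(Z)$ be the cohomology of the complex of smooth basic forms $\alpha$ such that $\alpha$ and $d\alpha$ satisfy every $(I_\sigma)$.

**Basic L² cohomology.** Choose generators $u_1,\dots,u_r$ of the dual cone $\sigma^\vee$, and define a Riemannian metric on $V$ by
$$g_\sigma=\sum_i\frac{du_i^2}{(1+|u_i|)^2}.$$
We write $\approx$ for comparability up to constant factors. A metric $g$ on $V$ is of *Poincaré type* if $g\approx g_\sigma$ on every thickening of every $\sigma\in\Sigma$. It defines a transverse Hermitian metric $g\oplus g$ and a norm on basic forms,
$$\|\alpha\|^2=\int_{G\times V}|\alpha|^2\det g\;d\gamma\,dx,$$
where $d\gamma$ is Haar measure.

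Let $H_{(2)}$ be the unreduced cohomology of the complex of basic L² forms whose distributional differential is L². Define $H^{p,q}_{(2)}$ in the same way, using complex forms and $\bar\partial$.

Finally, for an $n$-dimensional polytope $P\subset V^*$, put
$$\psi_P(x)=\max_{p\in P}\,(-p(x)),\qquad \varphi_P(x)=\log\int_Pe^{-p(x)}\,dp.$$
The normal fan of $P$ is the fan of domains of linearity of $\psi_P$.

### 1.3. The result

**Theorem.** *Let $\Sigma$ be any complete fan. Metrics of Poincaré type exist, and for each of them the following hold.*

**(a)** *There are isomorphisms of graded vector spaces*
$$IH_{\rm bas}(Z)\;\cong\; IH(\Sigma)\;\cong\; H_{(2)}.$$
*Every class in $H_{(2)}$ has a unique $G$-invariant harmonic representative.*

**(b)** *$H^{p,q}_{(2)}=0$ for $p\ne q$, and $H^{p,p}_{(2)}\cong IH^{2p}(\Sigma)\otimes\mathbb C$.*

**(c)** *If $\Sigma$ is the normal fan of $P$, then $\operatorname{Hess}\varphi_P$ is of Poincaré type and transversely Kähler. For this metric, the isomorphism $H_{(2)}\cong IH(\Sigma)$ carries multiplication by the Kähler form to multiplication by $\psi_P$. The invariant L² harmonic forms are of types $(p,p)$ and satisfy hard Lefschetz and the Hodge–Riemann relations for the integration pairing. In particular,*
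$$\psi_P^k:IH^{n-k}(\Sigma)\to IH^{n+k}(\Sigma)\quad\text{is bijective for all }k\ge0.\tag{HL$_n$}$$

**(d)** *If the data come from a manifold $M$ with a maximal torus action, then restriction $H_{\rm bas}(M)\to H_{(2)}$ is an isomorphism, and one recovers the ring isomorphism (1).*

The statement (HL$_n$) is Karu's theorem; only its proof is new. By [BBFK, BL], it implies that the even Betti numbers of $IH(\Sigma)$ form Stanley's toric $h$-vector. Hence **the toric $h$-numbers of every convex polytope are dimensions of spaces of L² harmonic forms**. This includes polytopes with no rational realization.

Formula (1) does not extend naively. For the fan over the faces of a cube, conewise linear functions modulo linear ones form a space of dimension $1$, whereas $\dim H^2_{(2)}=5$.

**Sources of the method.** The weighted homotopy operators in §5 go back to Cheeger [Ch] and Zucker [Zu]. Truncating by weight, with a Lefschetz theorem excluding the critical weight, is in the spirit of Looijenga [Lo]. The potential $\varphi_P$ comes from Gromov [Gr]. Flattening the boundary of a cone, as in §6, comes from [BBFK, BL].

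## 2. Combinatorial intersection cohomology

Let $A=\operatorname{Sym}V^*$ and $A_\sigma=\operatorname{Sym}V_\sigma^*$, with linear forms in degree $2$. For a graded $A$-module $N$, put $\overline N=N/A^+N$.

Give a fan the topology whose open sets are the subfans. We write $\sigma$ also for the fan of faces of $\sigma$, and $\partial\sigma$ for the fan of proper faces. A *minimal extension sheaf* is a sheaf $\mathcal L$ of graded $A$-modules such that:

1. $\mathcal L(0)=\mathbb R$;
2. each $\mathcal L(\sigma)$ is a finitely generated free $A_\sigma$-module;
3. $\overline{\mathcal L(\sigma)}\to\overline{\mathcal L(\partial\sigma)}$ is bijective for $\sigma\ne0$.

It is a module over the sheaf $\mathcal A$ of conewise polynomial functions. We use two facts from [BBFK, BL]. Neither depends on hard Lefschetz.

**(F1)** A minimal extension sheaf exists and is unique up to isomorphism. For a simplicial fan it is $\mathcal A$.

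**(F2)** If $\Sigma$ is complete, then $\mathcal L(\Sigma)$ is a finitely generated free $A$-module.

By definition, $IH(\Sigma)=\overline{\mathcal L(\Sigma)}$.

## 3. The metrics

Any two cones $\sigma,\tau$ of a fan have a *separating form*. This is a linear form $u$ with $u\ge0$ on $\sigma$, $u\le0$ on $\tau$, and $\sigma\cap u^\perp=\tau\cap u^\perp=\sigma\cap\tau$.

**Lemma 1.**

(i) *If $u\in\sigma^\vee$, then $\operatorname{dist}(x,\sigma\cap u^\perp)\le Cu(x)$ for $x\in\sigma$. Hence a subset of a thickening of $\sigma$ on which $u$ is bounded above lies in a thickening of $\sigma\cap u^\perp$.*

(ii) *The intersection of thickenings of $\sigma$ and $\tau$ lies in a thickening of $\sigma\cap\tau$.*

(iii) *If $\tau$ is a face of $\sigma$, possibly $\sigma$ itself, then $g_\sigma\approx g_\tau$ on each thickening of $\tau$, for any choices of generators.*

(iv) *A complete fan has a metric $g$ of Poincaré type. Every such $g$ is complete, is bounded above by a constant Euclidean metric, and satisfies $g_{x+z}\le C(1+|z|)^4g_x$.*

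*Proof.* (i) Write $x=\sum c_ja_j$ with $c_j\geq0$, where the $a_j$ generate $\sigma$. If $u(a_j)>0$, then $c_j\le u(x)/u(a_j)$.

(ii) Apply (i) to a separating form.

(iii) Let $u=\sum c_iu_i\in\sigma^\vee$ with $c_i\ge0$. On a thickening of $\sigma$ all the $u_i$ are bounded below, so $1+|u_i|\le C(1+|u|)$ whenever $c_i>0$. Therefore $du^2/(1+|u|)^2\le Cg_\sigma$, which proves independence of the generators. If $\tau=\sigma\cap u^\perp$, use the generators $u_i,u$ for $\sigma^\vee$ and $u_i,u,-u$ for $\tau^\vee$. The two resulting metrics are comparable everywhere.

(iv) Patch the $g_\sigma$ by a partition of unity subordinate to open thickenings. By (ii) and (iii), the result is of Poincaré type. Each $g_\sigma$ lies between $c(1+|x|)^{-2}$ and $C$ times the Euclidean metric. This gives completeness and the upper bound.

For the last inequality, let $x\in\sigma$ and $x+z\in\tau$. A separating form satisfies $0\le u(x)\le-u(z)$. By (i), some point of $\sigma\cap\tau$ lies within $C|z|$ of both $x$ and $x+z$. Moving a distance $R$ changes $g_\sigma$ or $g_\tau$ by a factor of at most $C(1+R)^2$. Apply this twice. ∎

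**Lemma 2.** *Let $\sigma$ be a maximal cone of the normal fan of $P$, and let $\psi_\sigma$ be the linear form equal to $\psi_P$ on $\sigma$. On every thickening of $\sigma$, we have $\operatorname{Hess}\varphi_P\approx g_\sigma$, and $d(\varphi_P-\psi_\sigma)$ has bounded $g_\sigma$-norm. In particular, $\operatorname{Hess}\varphi_P$ is of Poincaré type.*

*Proof.* Translate $P$ so that the vertex corresponding to $\sigma$ is $0$. This replaces $\varphi_P$ by $\varphi_P-\psi_\sigma$. The edge vectors $u_i\in P$ at $0$ generate $\sigma^\vee$.

Give $P$ the probability measure proportional to $e^{-p(x)}dp$. For $w\in V$,
$$d\varphi_P(w)=-\mathbb E\,p(w),\qquad \operatorname{Hess}\varphi_P(w,w)=\operatorname{Var}p(w).$$
It therefore suffices to prove
$$c\,g_\sigma(w,w)\le\operatorname{Var}p(w)\le\mathbb E\,p(w)^2\le C\,g_\sigma(w,w).\tag{2}$$
A bounded change of $x$ changes the density by a bounded factor. Since $\operatorname{Var}f=\min_s\mathbb E(f-s)^2$, it changes every term of (2) by a bounded factor. So we may assume $x\in\sigma$.

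Put $Q=\{p\in P:p(x)\le1\}$ and $\mu(w)=\max_Q|p(w)|$. The points $u_i/(1+u_i(x))$ lie in $Q$. Conversely, let $p=\sum c_iu_i\in Q$ with $c_i\ge0$. Evaluating at a fixed interior point of $\sigma$ gives $c_i\le C$, and evaluating at $x$ gives $c_iu_i(x)\le1$. Thus $c_i\le(C+1)/(1+u_i(x))$. It follows that $\mu(w)^2\approx g_\sigma(w,w)$.

By convexity, $\{p\in P:p(x)\le k\}\subset kQ$ for $k\ge1$. Summing over the layers $k-1\le p(x)<k$ gives
$$\int_Pe^{-p(x)}dp\approx\operatorname{vol}Q,\qquad \int_Pp(w)^2e^{-p(x)}dp\le C\mu(w)^2\operatorname{vol}Q.$$
This proves the upper bound in (2). It also shows that our measure dominates a constant multiple of the uniform probability measure on $Q$.

Shrink $Q$ by the factor $1/4$ towards a point where $p(w)$ is maximal, and also towards one where it is minimal. Each of the two copies has relative volume $4^{-n}$. Since $0\in Q$, the values of $p(w)$ on the two copies differ by at least $\mu(w)/2$. This proves the lower bound. The final assertion follows from Lemma 1(iii). ∎

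## 4. Invariant complexes

**Averaging.** For $X\in\mathfrak g$ we have
$$\exp(X)^*-1=dh_X+h_Xd,\qquad h_X=\int_0^1\iota_X\exp(tX)^*\,dt.$$
The operator $h_X$ preserves basic forms and the conditions $(I_\sigma)$. It is bounded on L² by Lemma 1(iv). Average this identity over a bounded fundamental domain of the lattice, as in [IKP]. It follows that $IH_{\rm bas}(Z)$ and $H_{(2)}$ are computed by $G$-invariant forms.

Until the end of §6, all forms are forms on $V^{\mathbb C}$ with coefficients depending only on $x$. For any fan $\Lambda$ in $V$, not necessarily complete, define two complexes.

- $K^{\rm int}(\Lambda)$ consists of the smooth $\alpha$ such that $\alpha$ and $d\alpha$ satisfy $(I_\sigma)$ for all nonzero $\sigma\in\Lambda$.
- $K^{(2)}(\Lambda)$ consists of the $\alpha$ such that $\alpha$ and $d\alpha$ are L² for $g_\sigma$ on every thickening of every $\sigma\in\Lambda$.

We write $K$ for either complex. For a complete fan, they compute $IH_{\rm bas}(Z)$ and $H_{(2)}$ respectively. Restriction to a subfan is an inclusion of complexes.

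Let $\xi_j\in V^*$ be linear coordinates, and let $\iota_j$ be contraction with $\partial/\partial y_j$. The $\iota_j$ preserve $K(\Lambda)$ and anticommute with $d$. Form the Cartan complex
$$C(\Lambda)=A\otimes K(\Lambda),\qquad D=d-\sum_j\xi_j\iota_j,\qquad E(\Lambda)=H(C(\Lambda)).$$
The *weight* of a monomial is its polynomial degree plus its number of factors $dy_j$. Both $K$ and $C$ are direct sums of subcomplexes of fixed weight. Let $K_b$ denote the weight $b$ part of $K$. Call a cohomology space *pure* if its weight $b$ part lies in degree $2b$ for every $b$.

We use two standard observations.

**(C1)** If linear forms $\ell_1,\dots,\ell_k$ are a regular sequence on $E\neq0$, then $H(C/(\ell)C)=E/(\ell)E$. This follows from the long exact sequences for multiplication by the $\ell_j$. In particular, $H(K)=\overline E$ if $E$ is free over $A$.

**(C2)** Filtering by polynomial degree gives a convergent spectral sequence $A\otimes H(K)\Rightarrow E$. If $H(K)$ lies in even degrees, it degenerates, so $E$ is free and $\overline E=H(K)$.

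**Lemma 3 (Mayer–Vietoris).** *Let $\sigma\ne0$ be a maximal cone of $\Lambda$, and put $\Lambda'=\Lambda\setminus\{\sigma\}$. Then the following sequence is exact:*
$$0\to K(\Lambda)\to K(\Lambda')\oplus K(\sigma)\to K(\partial\sigma)\to0.$$

*Proof.* Only surjectivity needs proof. Write $V=V_\sigma\oplus W$, and let $w$ be the $W$-component of $x$. Fix $v$ in the relative interior of $\sigma$. Let $u_i$ be the facet normals of $\sigma$ in $V_\sigma^*$, extended by zero on $W$ and normalized by $u_i(v)=1$.

Take a smooth function $\theta$ equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. Put
$$\chi(x)=\prod_i\theta\bigl(u_i(x)-|w|^2\bigr).$$
This function has three properties.

1. On a thickening of $\sigma$, the component $w$ is bounded, so the $i$-th factor varies only where $u_i$ is bounded. Hence $d\chi$ is $g_\sigma$-bounded there. By Lemma 1(i), $\operatorname{supp}(1-\chi)$ meets that thickening inside a union of thickenings of facets of $\sigma$.

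2. For $\tau\in\Lambda'$, the set $\operatorname{supp}\chi$ meets a thickening of $\tau$ inside a thickening of $\sigma\cap\tau$. Indeed, a separating form $u$ has $u(v)>0$. On $\operatorname{supp}\chi$ we have $x\in w+|w|^2v+\sigma$, so $u(x)\ge u(w)+|w|^2u(v)$ is bounded below. Now apply Lemma 1(i) to $\tau$ and $-u$.

3. If $\tau$ is a face of $\sigma$ and $a$ is sufficiently deep in $\tau$, then on $a+\tau+B$ every factor of $\chi$ either equals $1$ or is pulled back from $V/V_\tau$. For $\tau=\sigma$, all factors equal $1$. If $\tau\in\Lambda'$ is not a face of $\sigma$, then $\chi=0$ on $a+\tau+B$ for deep $a$, by property 2.

Let $\alpha\in K(\partial\sigma)$. Then $\chi\alpha\in K(\Lambda')$ and $(1-\chi)\alpha\in K(\sigma)$. For $K^{(2)}$ this follows from properties 1 and 2 and Lemma 1(iii). For $K^{\rm int}$ it follows from property 3. ∎

**A homotopy operator.** On $\mathbb R\times\mathbb R^k$, write a vector-valued form as $\alpha=\alpha_0(t)+dt\wedge\alpha_1(t)$. Fix a smooth $\kappa\ge0$ supported in $(0,1)$ with integral $1$, and set
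$$\Pi\alpha=\int\kappa(s)\alpha_0(s)\,ds,\qquad (h\alpha)(t)=\int\kappa(s)\int_s^t\alpha_1(s')\,ds'\,ds.$$
Then
$$dh+hd=1-\Pi,\qquad d\Pi=\Pi d.\tag{3}$$
By mollification, (3) also holds when $\alpha$ and $d\alpha$ are only locally L².

**Lemma 4.** *If $\Lambda$ lies in a subspace $V_0\subset V$, then $E(\Lambda)$ is the same whether computed in $V$ or in $V_0$. The identification is natural in $\Lambda$ and preserves weights, and $A$ acts through $\operatorname{Sym}V_0^*$.*

*Proof.* We may assume $V=\mathbb R\times V_0$, with first coordinate $t=x_1$. Thickenings may be replaced by products of an interval $[-T,T]$ with a thickening in $V_0$. On these, the metric is comparable to a product metric.

Thus $h$ and $\Pi$ preserve the L² conditions. They also preserve each $(I_\sigma)$, since they involve only contraction and integration over bounded intervals. By (3), the inclusion
$$K(\Lambda;V_0)\otimes\textstyle\bigwedge(dy_1)\subset K(\Lambda;V)$$
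is a quasi-isomorphism. It commutes with the $\iota_j$, so by the spectral sequence in (C2) it induces a quasi-isomorphism of Cartan complexes. The Cartan complex of the left side is $C(\Lambda;V_0)$ tensored with the Koszul complex $\mathbb R[\xi_1]\otimes\bigwedge(dy_1)$, which resolves $\mathbb R$. ∎

## 5. The cone formulas

**Proposition 5.** *Let $\dim\sigma=\dim V=n\ge1$.*

(i) *The map $H^k(K^{\rm int}(\sigma))\to H^k(K^{\rm int}(\partial\sigma))$ is bijective for $k<n$. Its source is zero for $k\ge n$.*

(ii) *If $2b<n$, then $K_b^{(2)}(\sigma)\to K_b^{(2)}(\partial\sigma)$ is a quasi-isomorphism. If $2b>n$, then $K_b^{(2)}(\sigma)$ is acyclic. If $2b=n$ and $K_b^{(2)}(\partial\sigma)$ is acyclic, then so is $K_b^{(2)}(\sigma)$.*

*Proof.* Fix $v$ in the interior of $\sigma$.

(i) Here $(I_\sigma)$ says that the components of degree at least $n$ vanish on some translate $a+\sigma$. So the two complexes agree in degrees at most $n-2$, and have the same cocycles in degree $n-1$. This proves the first assertion.

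Let $\alpha\in K^{\rm int}(\sigma)$ be closed of degree at least $n$. Let $T_t$ be the translation $x\mapsto x+tv$, and put
$$\beta=-\int_0^\infty\iota_vT_t^*\alpha\,dt,$$
where $\iota_v$ is contraction in the $x$-direction. On each thickening of $\sigma$, the integrand vanishes for $t$ larger than some $t_0$. So $\beta$ is smooth, $d\beta=\alpha$, and $\beta$ vanishes on $a+\sigma$. For a proper face $\tau$, condition $(I_\tau)$ for $\beta$ follows from $(I_\tau)$ for $\alpha$, applied to a ball containing $B+[0,t_0]v$.

(ii) **Step 1: a cylinder.** Let $u_i$ be the facet normals of $\sigma$, normalized by $u_i(v)=1$. Let $S=\{\min_iu_i=0\}$ be the boundary of $\sigma$. Projection identifies $S$ with $V/\mathbb Rv$ by a bi-Lipschitz map. Define $\Phi:\mathbb R\times S\to V$ by
$$\Phi(t,p)=\begin{cases}p+tv,&t\le0,\\ e^t(p+v)-v,&t\ge0.\end{cases}$$
Then $\min_iu_i(\Phi)$ equals $t$ or $e^t-1$ respectively, and $\Phi$ is a locally bi-Lipschitz homeomorphism. Pullback by such a map preserves locally L² forms with locally L² differential, and commutes with $d$ [GKS].

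The sets $\{t\ge-T\}=\sigma-Tv$ are cofinal with the thickenings of $\sigma$. The sets $\{|t|\le T\}$ are cofinal with the sets $S+B$. By Lemma 1(iii), we may use the metric $g_\sigma$ throughout.

On the facets of $S$, put $\vartheta_i=du_i/(1+u_i)$ and $g_S=\sum\vartheta_i^2$. On $\{t\ge-T\}$ we have
$$\Phi^*g_\sigma\approx\sum_i(\vartheta_i+c_i\,dt)^2,$$
where $c_i=1$ for $t>0$ and $c_i=(1+u_i(p))^{-1}$ for $t<0$. On the facet $u_j=0$, the $j$-th term is $dt^2$. Since $0<c_i\le1$, we obtain
$$\Phi^*g_\sigma\approx dt^2+g_S.$$
Moreover $1+|u_i(\Phi(t,p))|\approx e^t(1+u_i(p))$ on $\{t\ge -T\}$. So, as inner products on $V$,
$$(g_\sigma)_{\Phi(t,p)}\approx e^{-2t}(g_\sigma)_p.$$

A form of weight $b$ is a $\bigwedge^bV^*$-valued form on $V$, and $\det g_\sigma\,dx=(\det g_\sigma)^{1/2}d\mathrm{vol}_{g_\sigma}$. The squared norm on $\bigwedge^bV^*$ scales like $e^{2bt}$, while $(\det g_\sigma)^{1/2}$ scales like $e^{-nt}$. Hence, on $\{t\ge-T\}$,
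$$\|\alpha\|^2\approx\int e^{\lambda t}\bigl(\|\alpha_0(t)\|^2_{\mathcal H}+\|\alpha_1(t)\|_{\mathcal H}^2\bigr)dt,\qquad\lambda=2b-n.\tag{4}$$
Here $\mathcal H$ is the Hilbert space of $\bigwedge^bV^*$-valued forms on $S$. Its norm uses $g_S$ on forms, $g_\sigma$ on coefficients, and the measure $(\det g_\sigma)^{1/2}d\mathrm{vol}_{g_S}$.

Let $L\subset\mathcal H$ be the maximal domain of $d_S$, regarded as a complex of forms independent of $t$. The operators $h$ and $\Pi$ are bounded on $\{|t|\le T\}$ for $T\geq1$. By (3), the inclusion $L\subset K^{(2)}_b(\partial\sigma)$ is a quasi-isomorphism.

**Step 2: $\lambda<0$.** By (4), $L\subset K^{(2)}_b(\sigma)$. For $t\ge1$,
$$e^{\lambda t/2}\|h\alpha(t)\|\le\int_0^te^{\lambda(t-s)/2}\,e^{\lambda s/2}\|\alpha_1(s)\|\,ds.$$
Young's inequality shows that $h$ is bounded for the norm (4). So $L\subset K^{(2)}_b(\sigma)$ is also a quasi-isomorphism, which proves the first assertion.

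**Step 3: $\lambda>0$.** Put $h_\infty\alpha(t)=-\int_t^\infty\alpha_1(s)\,ds$. This operator is bounded for (4), again by Young's inequality. In (3), replace $\kappa(s)$ by $\kappa(s-N)$ and let $N\to\infty$. Then $\Pi\alpha\to0$, while $h\alpha\to h_\infty\alpha$ and $h\,d\alpha\to h_\infty d\alpha$ locally in L². Thus $dh_\infty+h_\infty d=1$.

**Step 4: $\lambda=0$ and $L$ acyclic.** The closed operator $d_S$ has image equal to its kernel, so its image is closed. Define $R:\mathcal H\to L$ as orthogonal projection onto $\ker d_S$, followed by the inverse of $d_S|_{L\cap(\ker d_S)^\perp}$. By the closed graph theorem, $R$ and $d_SR$ are bounded on $\mathcal H$. Also $d_SR+Rd_S=1$ on $L$.

For $\alpha\in K_b^{(2)}(\sigma)$, put $\tilde R\alpha=R\alpha_0-dt\wedge R\alpha_1$. If $\alpha$ has been mollified in $t$, then $\alpha_0(t)$ and $\alpha_1(t)$ lie in $L$, and
$$d\alpha=d_S\alpha_0+dt\wedge(\partial_t\alpha_0-d_S\alpha_1).$$
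Substituting gives $d\tilde R\alpha+\tilde Rd\alpha=\alpha$. Since $\tilde R$ is bounded for (4), this identity passes to the limit in distributions for every $\alpha$. So $K_b^{(2)}(\sigma)$ is acyclic. ∎

## 6. Proof of (a) and (c)

Consider the following statement, for both kinds of complex.

> **(S$_n$)** For every fan with cones of dimension at most $n$, in any vector space, $\Lambda\mapsto E(\Lambda)$ is a minimal extension sheaf, and every $E(\Lambda)$ is pure.

Lemma 4 gives (S$_0$), and (HL$_0$) is trivial. We prove both families of statements by a joint induction.

### Step A: (S$_{n-1}$) and (HL$_{n-1}$) imply (S$_n$)

Let $\dim\sigma=n$. We first check the axioms at $\sigma$. By Lemma 4, we may assume $V=V_\sigma$. Keep $v$ and $u_i$ as in §5, and choose $\xi\in V^*$ with $\xi(v)=1$.

Projection to $V'=V/\mathbb Rv\cong\ker\xi$ maps $\partial\sigma$ onto a complete fan $\Sigma'$, and is injective on the span of each cone. By (S$_{n-1}$), the sheaf $E|_{\partial\sigma}$ is therefore a minimal extension sheaf on $\Sigma'$, over $A'=\operatorname{Sym}V'^*\subset A$. The form $\xi$ acts on it as the function
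$$\psi=\max_i\,(-u_i|_{\ker\xi}).$$
This is $\psi_{P'}$ for the polytope $P'=\operatorname{conv}(u_i|_{\ker\xi})$, whose normal fan is $\Sigma'$.

By (F2) and (C1), the complex $C'=C(\partial\sigma)/A'^+C(\partial\sigma)$ has cohomology $I=IH(\Sigma')$, which is pure. The short exact sequence
$$0\to C'\xrightarrow{\ \xi\ }C'\to K(\partial\sigma)\to0$$
shows that $H(K_b(\partial\sigma))$ lies in degrees $2b-1$ and $2b$, and gives an exact sequence
$$0\to H^{2b-1}(K_b(\partial\sigma))\to I^{2b-2}\xrightarrow{\ \psi\ }I^{2b}\to H^{2b}(K_b(\partial\sigma))\to0.$$
By (HL$_{n-1}$), the middle map is injective for $2b\le n$ and surjective for $2b\ge n$.

Hence $K_b(\partial\sigma)$ is acyclic if $2b=n$. Moreover, the following three subspaces of $H(K(\partial\sigma))$ coincide:

- the part of weight less than $n/2$;
- the part of degree less than $n$;
- the even part, which is $I/\psi I=\overline{E(\partial\sigma)}$.

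For either complex, Proposition 5 now shows that restriction maps $H(K(\sigma))$ isomorphically onto $\overline{E(\partial\sigma)}$. In particular, $H(K(\sigma))$ is finite-dimensional and pure. By (C2), $E(\sigma)$ is finitely generated, free and pure, and $\overline{E(\sigma)}\to\overline{E(\partial\sigma)}$ is bijective.

By the graded Nakayama lemma, $E(\sigma)\to E(\partial\sigma)$ is onto. The long exact sequence of Lemma 3 therefore gives
$$E(\Lambda)=E(\Lambda')\times_{E(\partial\sigma)}E(\sigma).$$
Induction on the number of cones yields $E(\Lambda)=\varprojlim_{\tau\in\Lambda}E(\tau)$. So $E$ is a sheaf and is pure. This proves (S$_n$).

### Step B: (S$_n$) implies (a), (c) and (HL$_n$)

Let $\Sigma$ be complete and $\dim V=n$. By (F1), (F2) and (C1),
$$H(K(\Sigma))=\overline{E(\Sigma)}\cong IH(\Sigma),$$
and this space is pure. This gives the isomorphisms in (a).

Choose any lattice $N\subset V$, unrelated to $\Sigma$. By Lemma 1(iv), the manifold $Y=V^{\mathbb C}/N$ with metric $g\oplus g$ is complete. The complex $K^{(2)}(\Sigma)$ is the part of its L² complex invariant under the compact torus $V/N$, and is an orthogonal direct summand.

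Its cohomology is finite-dimensional, so its differential has closed range. Each class therefore has a unique representative in $\ker d\cap\ker d^*$. By completeness, these representatives form the space $\mathscr H$ of invariant L² solutions of $\Delta\alpha=0$ [De, VIII.3]. This finishes (a).

Now let $g=\operatorname{Hess}\varphi_P$, which is of Poincaré type by Lemma 2. The form $\omega=\sum g_{jk}\,dy_j\wedge dx_k$ is closed, so $Y$ is Kähler. For a maximal cone $\sigma$, put
$$\omega_A=\omega+\sum_j(\partial_j\varphi_P)\,\xi_j,\qquad \eta_\sigma=-\sum_j\partial_j(\varphi_P-\psi_\sigma)\,dy_j.$$
A direct computation gives $D\eta_\sigma=\omega_A-\psi_\sigma$, where $\psi_\sigma$ is regarded as an element of $A$.

The functions $\partial_j\varphi_P$ and the forms $\omega$ and $d\partial_j\varphi_P=\iota_j\omega$ are bounded. So the $D$-closed element $\omega_A$ acts on each $C(\Lambda)$. By Lemma 2, multiplication by $\eta_\sigma$ preserves $C(\sigma)$. Hence $\omega_A$ acts on $E(\sigma)$ as $\psi_\sigma$. Since $E$ is a sheaf, $\omega_A$ acts on $E(\Sigma)$ as $\psi_P$. Reducing modulo $A^+$, we find that $\omega$ acts on $H_{(2)}$ as $\psi_P$.

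On $Y$, the operator $\omega\wedge$, its adjoint and the projections onto types are pointwise bounded. They commute with the torus action and, by the Kähler identities, with $\Delta$ [De, VI.6]. They therefore preserve $\mathscr H\otimes\mathbb C$.

The pointwise isomorphism $\omega^k\wedge$ from degree $n-k$ to degree $n+k$ has a bounded inverse, which also commutes with $\Delta$. So it is an isomorphism on $\mathscr H$. This proves (HL$_n$).

The derivation $dx_j\mapsto dy_j$, $dy_j\mapsto-dx_j$ acts on $(p,q)$-forms by $i(p-q)$, so it preserves $\mathscr H$. It preserves degree and changes weight by $\pm1$. By purity, it vanishes on $\mathscr H$. Thus the forms in $\mathscr H$ have types $(p,p)$.

Finally, let $\alpha\in\mathscr H$ be nonzero and primitive of degree $2p\le n$. Integrating the pointwise Hodge–Riemann inequality gives
$$(-1)^p\int_Y\alpha\wedge\alpha\wedge\omega^{n-2p}>0.$$
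This proves (c) and closes the induction. ∎

## 7. Proof of (b)

On invariant forms, $\bar\partial=\frac i2\sum_j d\bar\zeta_j\wedge\partial/\partial x_j$. The substitution $dx_j\mapsto d\bar\zeta_j$, $dy_j\mapsto d\zeta_j$ changes norms by constants and carries $d$ to a constant multiple of $\bar\partial$. So the invariant part of $H^{p,q}_{(2)}$ is $H^{p+q}(K^{(2)}_p(\Sigma))\otimes\mathbb C$. By purity, this is the answer stated in (b).

It remains to show that the nontrivial characters of $G$ contribute nothing. The characters occurring in basic forms are trivial on $\exp\mathfrak r$, so they form a discrete subgroup of $V^*$. A basic form of character $u\neq0$ can be written $\alpha=e^{2\pi iu(\zeta)}\beta$ with $\beta$ invariant. Then
$$\bar\partial\alpha=e^{2\pi iu(\zeta)}\bar\partial\beta,\qquad\|\alpha\|^2=\|\beta\|_u^2:=\int_V|\beta|^2e^{-4\pi u(x)}\det g\,dx.$$
After the substitution above, we must contract the $d$-complex with norm $\|\cdot\|_u$.

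Choose a Euclidean unit vector $v$ with $u(v)=-|u|$, and let $T_t$ be translation by $tv$. By Lemma 1(iv), there are constants $C$ and $k$, independent of $u$, such that
$$\|T_t^*\beta\|_u\le C(1+t)^ke^{-2\pi|u|t}\|\beta\|_u\qquad(t\ge0).$$
Hence $h_u=-\int_0^\infty\iota_vT_t^*\,dt$ is bounded and satisfies $dh_u+h_ud=1$. By discreteness, $|u|$ is bounded below, so the $h_u$ are uniformly bounded. Their Hilbert direct sum contracts the orthogonal complement of the invariant forms. ∎

## 8. Proof of (d)

By Ishida's classification [Is], $M=X/\exp\mathfrak h$. Here $X$ is a smooth toric variety whose fan in $\mathfrak g$ projects bijectively onto a complete simplicial fan $\Sigma$ in $V$. The set $M^\circ$ is open and dense in $M$.

For a subfan $\Lambda$, let $K^\infty(\Lambda)$ be the algebra of smooth invariant basic forms on the corresponding open subset of $M$. Let $E^\infty(\Lambda)$ be its Cartan cohomology. By averaging, $K^\infty(\Sigma)$ computes $H_{\rm bas}(M)$.

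Let $\dim\sigma=k$, and choose a splitting $\mathfrak g=\mathfrak g_\sigma\oplus W\oplus\mathfrak r$. The universal cover of the affine chart of $X$ for $\sigma$ is $\mathbb C^k\times W^{\mathbb C}\times\mathfrak r^{\mathbb C}$, and the pulled-back foliation runs along the last factor. So $K^\infty(\sigma)$ consists of the smooth $T^k\times W$-invariant forms on $\mathbb C^k\times W^{\mathbb C}$, with coordinates $z_j=e^{2\pi i\zeta_j}$ on $\mathbb C^k$. Contracting $\mathbb C^k\times iW$ linearly to the origin gives $E^\infty(\sigma)=A_\sigma$ as an algebra.

Property 3 of the cutoff $\chi$ shows that Lemma 3 also holds for $K^\infty$. Since $A_\sigma\to\mathcal A(\partial\sigma)$ is onto for simplicial $\sigma$, induction on the number of cones gives $E^\infty=\mathcal A$ as sheaves of algebras.

The algebra $\mathcal A(\Sigma)$ is the Stanley–Reisner ring, with $u\in V^*$ corresponding to $\sum u(a_i)v_i$. So (F1), (F2) and (C1) give the ring isomorphism (1).

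On a thickening of $\sigma$, we have
$$|dz_j|_g\le Ce^{-2\pi x_j}(1+|x_j|)\le C',\qquad \det g\approx\prod_{j\le k}(1+|x_j|)^{-2}.$$
Thus smooth basic forms on $M$ are bounded and the total volume is finite, so these forms are L². The inclusion $K^\infty\subset K^{(2)}$ induces a morphism $\mathcal A\to E$ sending $1$ to the class of the constant function $1$. By (F1), each $E(\sigma)$ is free of rank one over $A_\sigma$, generated by that class. So this morphism is an isomorphism. Taking global sections and reducing modulo $A^+$ proves (d). ∎
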